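\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\arrow}{\longrightarrow}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\renewcommand{\bar}{\overline}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE\bf Hypercomplex deformations and limits\\[3mm] of hyperk\"ahler manifolds}
\end{center}
\begin{center}
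Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\hspace{0.1\linewidth}
\begin{minipage}[t]{0.75\linewidth}
{\bf Abstract}\\
Let $M$ be a compact manifold. We prove that the hypercomplex structures on $M$ which admit a hyperk\"ahler metric form an open and closed subset of the space of all hypercomplex structures, even in the $C^0$-topology. In particular, every hypercomplex deformation in the large of a compact hyperk\"ahler manifold is hyperk\"ahler. The corresponding statement for a single complex structure is false. The proof rests on a vanishing theorem for the Pontryagin forms of the Obata connection. In the Appendix we show that the compactness of $M$ is essential.
\end{minipage}
}

{\small \tableofcontents}

\section{Hypercomplex manifolds and their deformations}

A {\bf hypercomplex structure} on a manifold $M$ is a triple $I,J,K$ of integrable complex structures with $IJ=-JI=K$. All manifolds in this paper are connected, and all structures are smooth. By \cite{Ob}, there is exactly one torsion-free connection $\nabla$ for which $I$, $J$ and $K$ are parallel, {\bf the Obata connection}. We say that $(I,J,K)$ is {\bf of hyperk\"ahler type} if $\nabla$ preserves some Riemannian metric. After averaging over $I,J,K$, such a metric becomes hyperk\"ahler.

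For complex manifolds, the behaviour of the K\"ahler condition in families is a classical subject. The condition is open (\cite{KS}) and is not closed (\cite{Hi}). Catanese proved that a deformation in the large of a complex torus is again a torus (\cite{Ca}). Limits of hyperk\"ahler manifolds were studied by Perego, by Li, and by Liu and Shen (\cite{Pe}, \cite{Li1}, \cite{LS1}). The strongest result is \cite[Theorem 1]{LS2}: in a connected holomorphic family with one K\"ahler fibre satisfying $c_1=0$, all fibres are bimeromorphic to K\"ahler manifolds. One cannot ask for a K\"ahler metric here. Irreducible hyperk\"ahler manifolds have smooth non-K\"ahler limits in every even complex dimension $\geq 4$ (\cite[Theorem 8.1]{Li2}).

The local deformation theory of hypercomplex structures is due to Pedersen and Poon (\cite{PP}). We are concerned with the global problem.

\begin{question}\label{main_question}
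Consider a connected family of compact hypercomplex manifolds, one of which is of hyperk\"ahler type. Are all of them of hyperk\"ahler type?
\end{question}

In real dimension 4 the answer is positive by Boyer's classification (\cite{Bo}). For smooth families containing a torus it follows from \cite{Ca} and a theorem of Pipitone Federico and Verbitsky (\cite{PV}). We are not aware of other cases where it was known. Note that a K\"ahler metric on $(M,I)$ has no evident reason to be compatible with $J$. Verbitsky calls a hypercomplex structure {\bf exotic} if $(M,I)$ is K\"ahler but $(I,J,K)$ is not of hyperk\"ahler type (\cite{V1}). Note also that the existence of an HKT-metric, the usual substitute for a hyperk\"ahler metric, is not even an open condition (\cite{FG}).

We answer Question \ref{main_question} in all dimensions. No control of the derivatives of $I,J,K$ along the family is required.

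\begin{theorem}\label{main}
Let $M$ be a compact manifold. Equip the set of hypercomplex structures on $M$ with the topology of uniform convergence of the tensors $I,J,K$. Then the structures of hyperk\"ahler type form an open and closed subset.
\end{theorem}

Openness is Theorem \ref{open}, and closedness is Theorem \ref{closed}. The second is the main point. If the hyperk\"ahler metrics degenerate while the hypercomplex structures converge, the limit acquires a parallel subbundle $F\subset TM$ with a parallel metric. A formula of Hitchin and Sawon forces the leaves of $F$ to be flat. We prove that in this situation $F$ lies in the kernel of all Pontryagin forms (Theorem \ref{vanishing}). This contradicts the non-vanishing of the $\hat A$-genus of a simply connected compact hyperk\"ahler manifold.

\begin{remark}
Theorem \ref{main} implies that the space of structures of hyperk\"ahler type modulo isotopy is a union of connected components of the Teichm\"uller space of hypercomplex structures. For maximal holonomy, these components are therefore described by the Torelli theorem of Amerik and Verbitsky (\cite{AV}). We make no claim about the remaining components.
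\end{remark}

\section{Holomorphic forms and parallel forms}

Let $(M,I,J,K)$ be hypercomplex, $\dim_\R M=4n$. Unless stated otherwise, Hodge types refer to $I$. For a complex tangent vector $v$ and a complex form $\eta$, put
\[
v^\dagger:=J\bar v,\qquad \eta^\dagger:=\bar{J^*\eta}.
\]
These operators are antilinear and parallel, and they preserve $T^{1,0}M$ and $\Lambda^{p,0}M$. On vectors and on 1-forms, the square of $\dagger$ is $-1$.

\begin{definition}
A $(2p,0)$-form $\eta$ is {\bf $J$-real} if $\eta^\dagger=\eta$. A $J$-real $(2,0)$-form $\Omega$ is {\bf positive} if $\Omega(v,v^\dagger)>0$ for all non-zero $v\in T^{1,0}M$.
\end{definition}

The formula $\Omega=g(J\cdot,\cdot)+\sqrt{-1}\,g(K\cdot,\cdot)$ identifies quaternionic Hermitian metrics with positive $(2,0)$-forms. Thus the structure is of hyperk\"ahler type exactly when it has a parallel positive $(2,0)$-form.

Parallel forms can be recognized without mentioning the connection. For the canonical bundle, the following use of $\dagger$ and of the equality $\nabla^{0,1}=\bar\partial$ can be found in \cite{V2}.

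\begin{claim}\label{parallel}
Let $\eta$ be a $(p,0)$-form such that $\eta$ and $\eta^\dagger$ are holomorphic. Then $\nabla\eta=0$.
\end{claim}

\begin{proof}
For vector fields $v,w$ of type $(1,0)$ we have $\nabla_{\bar v}w=[\bar v,w]^{1,0}$, because $\nabla$ has no torsion and preserves types. Hence $\nabla^{0,1}=\bar\partial$ on $T^{1,0}M$ and on its tensor powers. This gives $\nabla_{\bar v}\eta=0$ and $(\nabla_v\eta)^\dagger=\nabla_{\bar v}(\eta^\dagger)=0$.
\end{proof}

The connection involves derivatives of $I,J,K$, and we have no control of it under uniform convergence. Holomorphic forms behave better.

\begin{lemma}\label{compactness}
Let $M$ be compact, and let $I_k$ be complex structures converging uniformly to a complex structure $I$. Let $\eta_k$ be closed $(p,0)$-forms on $(M,I_k)$, bounded in $L^2$. Then a subsequence converges in $L^2$, and almost everywhere, to a closed holomorphic $p$-form on $(M,I)$.
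\end{lemma}

\begin{proof}
Decompose $\eta_k$ into types with respect to $I$. Pointwise, $|\eta_k-\eta_k^{p,0}|\leq\varepsilon_k|\eta_k|$ with $\varepsilon_k\to0$. The $(p,1)$-part of $d\eta_k=0$ reads
\[
\bar\partial\eta_k^{p,0}=-\partial\eta_k^{p-1,1},
\]
and the right hand side tends to zero in the Sobolev space $W^{-1,2}$. Let $G$ be the Green operator of the Dolbeault Laplacian, and $H$ the orthogonal projection onto holomorphic $p$-forms. The operator $G\bar\partial^*:W^{-1,2}\arrow L^2$ is bounded. Therefore
\[
\eta_k^{p,0}-H\eta_k^{p,0}=G\bar\partial^*\bar\partial\eta_k^{p,0}
\]
tends to zero in $L^2$. The forms $H\eta_k^{p,0}$ are bounded in a finite-dimensional space, so a subsequence of $\eta_k$ converges in $L^2$ to a holomorphic form. The limit is closed, and a further subsequence converges almost everywhere.
\end{proof}

\section{Small deformations}

The stability theorem of Kodaira and Spencer assumes that derivatives of the complex structures are close. The part of it which we need is true without this assumption.

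\begin{lemma}\label{stability}
Let $(M,I)$ be a compact K\"ahler manifold, $h:=h^{2,0}(M,I)$, and let $I'$ be a complex structure sufficiently $C^0$-close to $I$. Then the space of closed $(2,0)$-forms on $(M,I')$ has dimension at least $h$.
\end{lemma}

\begin{proof}
Put $C^*:=\Lambda^{0,*}_I\oplus\Lambda^{1,*-1}_I$. This subbundle of $\Lambda^*M\otimes\C$ is complementary both to $\bigoplus_{p\geq2}\Lambda^{p,q}_I$ and to $\bigoplus_{p\geq2}\Lambda^{p,q}_{I'}$. Denote by $\pi$, $\pi'$ the corresponding projections to $C^*$. Their kernels are preserved by $d$. Therefore the operators $d_0:=\pi d$ and $d':=\pi'd$ on $C^*$ have square zero, and $d'\pi'=\pi'd$. No derivative of $\pi'$ enters $d'$, so
\begin{equation}\label{small}
\|(d'-d_0)\xi\|_{L^2}\leq\varepsilon\|\xi\|_{W^{1,2}},
\end{equation}
where $\varepsilon\to0$ as $I'\to I$ uniformly.

The complex $(C^*,d_0)$ is an extension of two Dolbeault complexes. Hence it is elliptic, and its space $\mathcal H$ of harmonic elements of degree 2 satisfies
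\[
\dim\mathcal H\leq h^{0,2}+h^{1,1}=b_2(M)-h .
\]
Let $Q$ be the orthogonal projection of $L^2(C^2)$ onto the closed subspace $B:=d_0(W^{1,2}(C^1))$. By \eqref{small}, the map $Qd':W^{1,2}(C^1)\arrow B$ is surjective. To each harmonic 2-form $\gamma$ on the K\"ahler manifold $M$ we may therefore assign, linearly, a 1-form $\theta\in W^{1,2}$ such that
\[
\xi:=\pi'(\gamma+d\theta)
\]
satisfies $Q\xi=0$. Then $d'\xi=0$ and $d_0^*\xi=0$ in the sense of distributions. The operator $d'\oplus d_0^*$ has smooth coefficients, and its symbol is injective, being close to that of $d_0\oplus d_0^*$. So $\xi$ is smooth.

The forms $\gamma$ for which $\xi\perp\mathcal H$ form a space of dimension $\geq h$. For these $\gamma$ the elliptic estimate and \eqref{small} give
\[
\|\xi\|_{W^{1,2}}\leq c\|d_0\xi\|_{L^2}\leq c\,\varepsilon\|\xi\|_{W^{1,2}},
\]
with $c$ independent of $I'$. Hence $\xi=0$ once $c\,\varepsilon<1$. This means that $\gamma+d\theta$ has type $(2,0)$ for $I'$. Being closed, it is holomorphic, and thus smooth. Its cohomology class is $[\gamma]$, which proves the lemma.
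\end{proof}

To make these forms parallel we use a degree argument on the twistor line, of the kind familiar from the theory of twistor structures (\cite{Si}).

\begin{theorem}\label{open}
Let $M$ be compact, and let hypercomplex structures $(I_k,J_k,K_k)$ converge uniformly to a structure $(I,J,K)$ of hyperk\"ahler type. Then $(I_k,J_k,K_k)$ is of hyperk\"ahler type for all large $k$.
\end{theorem}

\begin{proof}
A hypercomplex structure induces a family of complex structures $L_\zeta$, $\zeta\in\C P^1$. The $(1,0)$-forms of $L_\zeta$ are $\alpha+\zeta J^*\alpha$, where $\alpha\in\Lambda^{1,0}_IM$. The exterior square of $\alpha\mapsto\alpha+\zeta J^*\alpha$ is an isomorphism
\[
A_\zeta:\Lambda^{2,0}_IM\arrow\Lambda^{2,0}_{L_\zeta}M,
\]
quadratic in $\zeta$, with constant term $\operatorname{Id}$ and leading term $\zeta^2J^*$. Near $\zeta=\infty$ we use $\zeta^{-2}A_\zeta$ instead. Put
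\[
W(\zeta):=\ker(d\circ A_\zeta),\qquad V(\zeta):=A_\zeta W(\zeta).
\]
So $V(\zeta)$ is the space of closed $(2,0)$-forms on $(M,L_\zeta)$. We write $W_k,V_k$ for the same spaces built from $(I_k,J_k,K_k)$.

On a compact hyperk\"ahler manifold, holomorphic forms are parallel by Bochner's theorem (\cite{Bes}). Therefore $W(\zeta)$ does not depend on $\zeta$. Denote its dimension by $h$.

Consider any sequence $\zeta_k\to\zeta$. By Lemma \ref{stability}, $\dim V_k(\zeta_k)\geq h$ for large $k$. By Lemma \ref{compactness}, orthonormal systems in $V_k(\zeta_k)$ subconverge to orthonormal systems in $V(\zeta)$, and $V(\zeta)$ embeds in $H^2(M,\C)$. The same holds along any subsequence of indices. Since $\C P^1$ is compact, we conclude that for large $k$ and all $\zeta$ the space $V_k(\zeta)$ has dimension $h$, embeds in $H^2(M,\C)$, and has image uniformly close to that of $V(\zeta)$.

Fix such a $k$. The operators $d\circ A_\zeta:W^{1,2}\arrow L^2$ of the $k$-th structure have injective symbol, hence closed range. They are holomorphic in $\zeta$, and their kernels have constant dimension. It follows that $W_k$ is a holomorphic subbundle of the trivial Hilbert bundle over $\C P^1$. Indeed, after composing with the orthogonal projection onto the range at $\zeta_0$, we obtain near $\zeta_0$ a holomorphic family of surjections with the same kernels.

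The maps $A_\zeta$ identify $V_k$ with $W_k\otimes\mathcal O(-2)$, and $V$ with $W\otimes\mathcal O(-2)$. As $V_k$ and $V$ are close subbundles of $H^2(M,\C)\times\C P^1$, we obtain $\deg W_k=\deg W=0$. The degree of a holomorphic subbundle of a trivial Hermitian bundle is a negative multiple of the squared $L^2$-norm of its second fundamental form. Hence $W_k(\zeta)$ is independent of $\zeta$. The equality $W_k(0)=W_k(\infty)$ says that $J_k^*\eta$ is closed for each closed $(2,0)$-form $\eta$ on $(M,I_k)$. By Claim \ref{parallel}, all these forms are parallel.

Let $\Omega\in V(0)$ be the positive form of a hyperk\"ahler metric. There are forms $\eta_k\in V_k(0)$ converging to $\Omega$ in $L^2$. Their $J_k$-real parts are parallel and converge to $\Omega$ as well. For large $k$ they are positive at some point, and therefore at every point.
\end{proof}

\section{Parallel subbundles with flat leaves}

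The results of this section are local.

\subsection{Curvature of the Obata connection}

We recall the symmetries of the curvature $R$ of $\nabla$ (see \cite{Sa}). For each induced complex structure $L$, the $(0,2)$-part of $R$ vanishes on $T^{1,0}_LM$, since $\nabla^{0,1}=\bar\partial$. As $R$ is real and takes values in $\HH$-linear endomorphisms, it has type $(1,1)$ for every $L$. In other words, $R$ is an $SU(2)$-invariant 2-form. For $u,v,w\in T^{1,0}M$ put
\[
\rho(u,v,w):=R(u,Jv)w.
\]
The tensor $\rho$ determines $R$. It is symmetric in $u,v$ because $R(Jx,Jy)=R(x,y)$, and in $u,w$ by the first Bianchi identity. So $\rho$ is totally symmetric. The reality of $R$ gives
\begin{equation}\label{reality}
\rho(u,v,w)^\dagger=\rho(u^\dagger,v^\dagger,w^\dagger).
\end{equation}
By the second Bianchi identity, $(\nabla_z\rho)(u,v,w)$ and $(\nabla_{Jz}\rho)(u,v,w)$ are totally symmetric in $z,u,v,w\in T^{1,0}M$.

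The next formula is a pointwise form of the Jacobi identity for the Atiyah class, which underlies the theory of Rozansky--Witten invariants (\cite{Ka}, \cite{HS}).

\begin{claim}\label{jacobi}
For $u,v,a\in T^{1,0}M$,
\[
\big(\nabla^2_{u,Jv}\rho-\nabla^2_{v,Ju}\rho\big)(a,a,a)
=3\rho\big(u,a,\rho(v,a,a)\big)-3\rho\big(v,a,\rho(u,a,a)\big).
\]
\end{claim}

\begin{proof}
Apply the second Bianchi identity and commute the derivatives:
\begin{align*}
(\nabla^2_{u,Jv}\rho)(a,a,a)&=(\nabla^2_{u,Ja}\rho)(v,a,a)\\
&=(\nabla^2_{Ja,u}\rho)(v,a,a)-\rho\big(\rho(u,a,v),a,a\big)\\
&\quad+\rho\big(u,a,\rho(v,a,a)\big)-2\rho\big(v,a,\rho(u,a,a)\big).
\end{align*}
The two terms in the middle line are symmetric in $u,v$. Antisymmetrization gives the claim.
\end{proof}

\subsection{A lemma on cubic forms}

The following lemma says that a non-zero cubic polynomial on $\C^{2r}=\HH^r$ never Poisson commutes with its quaternionic conjugate.

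\begin{lemma}\label{cubic}
Let $E$ be a finite-dimensional complex vector space with an antilinear operator $\dagger$ of square $-1$. Let $\omega\in\Lambda^2E^*$ satisfy $\omega(a^\dagger,b^\dagger)=\bar{\omega(a,b)}$ and $|a|^2:=\omega(a,a^\dagger)>0$ for $a\neq0$. Let $*$ be a bilinear product on $E$ such that $\omega(a*b,c)$ is totally symmetric, and put $a\circ b:=(a^\dagger*b^\dagger)^\dagger$. If
\[
\omega(a*a,\,a\circ a)=0\quad\text{for all }a\in E,
\]
then the product $*$ is zero.
\end{lemma}

\begin{proof}
The forms $p(a,b,c):=\omega(a*b,c)$ and $q(a,b,c):=\omega(a\circ b,c)$ are totally symmetric. Put $X(a,b,c,d):=\omega(a*b,c\circ d)$. From the definitions,
\begin{equation}\label{X_conjugate}
\bar{X(a,b,c,d)}=X(c^\dagger,d^\dagger,a^\dagger,b^\dagger),\qquad
X(a,b,a^\dagger,b^\dagger)=|a*b|^2.
\end{equation}
We write tensors in a unitary basis $e_i$ and sum over repeated indices. The tensor $\tau:=\sum e_i\otimes e_i^\dagger$ is skew-symmetric, and $X_{abcd}=\tau^{ij}p_{abi}q_{cdj}$. Polarization of the hypothesis gives
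\begin{equation}\label{polarized}
X_{abcd}+X_{cdab}+X_{acbd}+X_{adbc}+X_{bcad}+X_{bdac}=0.
\end{equation}
Multiply \eqref{polarized} by $\bar{X_{abcd}}$ and sum. Since $X_{abcd}$ is symmetric in $a,b$ and in $c,d$, the last four terms all contribute the same number $S$. By \eqref{X_conjugate},
\[
S=\tau^{aa'}\tau^{bb'}\tau^{cc'}\tau^{dd'}\tau^{ij}\tau^{kl}\;
p_{aci}\,q_{bdj}\,p_{c'd'k}\,q_{a'b'l}.
\]
Rename the indices by
\[
c\leftrightarrow c',\quad a\leftrightarrow k,\quad i\leftrightarrow d',\quad a'\leftrightarrow l,\quad j\leftrightarrow d.
\]
This exchanges the two factors $p$, preserves each factor $q$, and transposes exactly three factors $\tau$. Hence $S=-S=0$.

Let $X^t_{abcd}:=X_{cdab}$. We have shown that $X+X^t$ is orthogonal to $X$. As $t$ is a unitary involution, this implies $X+X^t=0$. Evaluating on $(a,b,a^\dagger,b^\dagger)$, we obtain $|a*b|^2+|a^\dagger*b^\dagger|^2=0$.
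\end{proof}

\subsection{Vanishing of the Pontryagin forms}

Let $F\subset TM$ be a parallel quaternionic subbundle. The curvature operators preserve $F$, so $\rho(u,v,a)\in F^{1,0}$ for $a\in F^{1,0}$. By the symmetry of $\rho$,
\begin{equation}\label{bott}
R(f,x)(TM)\subset F\qquad\text{for all } f\in F,\ x\in TM.
\end{equation}
Denote by $R_F\in\Lambda^2F^*\otimes\operatorname{End}F$ the restriction of $R$. This is the curvature of the leaves of the foliation $F$.

\begin{theorem}\label{vanishing}
Let $M$ be a hypercomplex manifold, and $F\subset TM$ a parallel quaternionic subbundle carrying a parallel quaternionic Hermitian metric. Assume that $R_F=0$. Then $R(f,x)F=0$ for all $f\in F$, $x\in TM$, and
\[
\iota_f\Tr(R^{j})=0\qquad\text{for all } f\in F,\ j\geq1.
\]
\end{theorem}

\begin{proof}
The restriction of $\rho$ to $F^{1,0}$ vanishes. Since $F$ is parallel, the same is true of all covariant derivatives of $\rho$, taken in arbitrary directions. Thus the left hand side of Claim \ref{jacobi} is zero for $a\in F^{1,0}$ and all $u,v$.

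Fix a point of $M$ and a vector $u\in T^{1,0}M$ at this point. Let $E$ be the fibre of $F^{1,0}$, and $\omega$ the positive $(2,0)$-form of the metric on $F$. For $a,b\in E$ put $a*b:=\rho(u,a,b)\in E$. The operator $R(u,Ja)$ annihilates the parallel form $\omega$, so $\omega(a*b,c)$ is totally symmetric. By \eqref{reality}, $a\circ b=\rho(u^\dagger,a,b)$. Claim \ref{jacobi} with $v=u^\dagger$ gives
\[
a*(a\circ a)=a\circ(a*a).
\]
Apply $\omega(\cdot,a)$ to this equation. Using the symmetry of the two cubic forms, we get $\omega(a*a,a\circ a)=\omega(a\circ a,a*a)$, so both sides vanish. By Lemma \ref{cubic}, $\rho(u,a,b)=0$ for all $a,b\in E$. This proves the first assertion.

Together with \eqref{bott}, it shows that $R(f,x)$ acts by zero on $F$ and on $TM/F$. All curvature operators preserve $F$. Hence any product of curvature operators containing the factor $R(f,x)$ has trace zero.
\end{proof}

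We also need a way to detect the vanishing of $R_F$ in cohomology. Let $\Theta\neq0$ be a parallel $J$-real $(2n,0)$-form, and $\beta$ a parallel $J$-real $(2n-2,0)$-form. Define a parallel bivector $\sigma=\beta/\Theta\in\Lambda^2T^{1,0}M$ by
\[
\xi\wedge\beta=\sigma(\xi)\,\Theta,\qquad \xi\in\Lambda^{2,0}M.
\]
We call $\sigma$ {\bf semipositive} if the Hermitian form $\alpha\mapsto\sigma(\alpha^\dagger\wedge\alpha)$ on $\Lambda^{1,0}M$ is non-negative. In this case, at each point,
\[
\sigma=\sum_{i=1}^re_i\wedge e_i^\dagger
\]
for some linearly independent vectors $e_i,e_i^\dagger$. Their span is the annihilator of the kernel of this Hermitian form. It equals $F^{1,0}$ for a parallel quaternionic subbundle $F$, {\bf the support of $\sigma$}. The inverse of $\sigma$ on $F^{1,0}$ gives a parallel quaternionic Hermitian metric on $F$, for which $e_i,e_i^\dagger$ is a unitary basis.

\begin{claim}\label{positivity}
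Let $\sigma=\beta/\Theta$ be semipositive, with support $F$. Then
\[
\Tr(R\wedge R)\wedge\beta\wedge\bar\beta=c\,|R_F|^2\,\Theta\wedge\bar\Theta,
\]
where $c>0$ is a universal constant.
\end{claim}

\begin{proof}
The left hand side equals $\Tr(R\wedge R)(\sigma\wedge\bar\sigma)\,\Theta\wedge\bar\Theta$. Only the restriction of $\Tr(R\wedge R)$ to $F$ matters, and by \eqref{bott} this restriction is $\Tr(R_F\wedge R_F)$. In an orthonormal frame, $R_F$ is a skew-symmetric matrix of real $SU(2)$-invariant 2-forms $\gamma_{st}$. So $\Tr(R_F\wedge R_F)=-\sum\gamma_{st}\wedge\gamma_{st}$.

Any real $SU(2)$-invariant 2-form $\gamma$ satisfies $\gamma(a^\dagger,Jb^\dagger)=\bar{\gamma(a,Jb)}$ for $a,b\in F^{1,0}$. Since $\bar\sigma=\sum Je_j\wedge Je_j^\dagger$, we find
\[
-(\gamma\wedge\gamma)(\sigma\wedge\bar\sigma)
=2\sum_{i,j}\Big(|\gamma(e_i,Je_j)|^2+|\gamma(e_i,Je_j^\dagger)|^2\Big),
\]
which is a fixed positive multiple of $|\gamma|^2$.
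\end{proof}

For a hyperk\"ahler metric with positive form $\Omega$ on a compact manifold, we may take $\Theta=\Omega^n$ and $\beta=\Omega^{n-1}$. This gives the well-known identity
\begin{equation}\label{energy}
\int_M\Tr(R\wedge R)\wedge\Omega^{n-1}\wedge\bar\Omega^{n-1}=c_n\|R\|^2_{L^2},\qquad c_n>0.
\end{equation}

\section{Limits of hyperk\"ahler structures}

\subsection{Normalized hyperk\"ahler metrics}

We use two published results. The first is the decomposition theorem (\cite{Bea}). The fundamental group of a compact hyperk\"ahler manifold is virtually abelian, and its universal cover is a product $\HH^m\times X_1\times\dots\times X_s$, where each $X_i$ is compact and simply connected, with holonomy $Sp(n_i)$. For such a factor $\hat A[X_i]=n_i+1$.

The second is the formula of Hitchin and Sawon.

\begin{theorem}[\cite{HS}]\label{hitchin_sawon}
Let $X$ be a compact hyperk\"ahler manifold of real dimension $4r$ with holonomy $Sp(r)$. Then
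\[
\|R\|_{L^2}^{2r}=(192\pi^2r)^r\,\Vol(X)^{r-1}\sqrt{\hat A}\,[X].
\]
In particular, $\sqrt{\hat A}\,[X]>0$.
\end{theorem}

Assume now that $M$ is a compact hyperk\"ahler manifold and that $\pi_1(M)$ is free abelian. The group $\pi_1(M)$ acts on the factor $\HH^m$ properly and cocompactly, and it acts faithfully because it has no torsion. By Bieberbach's theorem it contains a lattice of translations. Being abelian, it consists of translations. Thus $M$ is fibred over a flat torus $T$ of dimension $4m=b_1(M)$, with fibre $X=\prod X_i$, and $H^1(M,\R)$ is the space of parallel 1-forms.

Without changing $I,J,K$, we may replace the metric on $\HH^m$ by any constant quaternionic Hermitian metric. We may also rescale each $X_i$ to have volume 1. The result descends to $M$, since the deck transformations permute the factors $X_i$ isometrically. A hyperk\"ahler metric with $\Vol(X_i)=1$ for all $i$ will be called {\bf normalized}. For such a metric $\Vol(M)=\Vol(T)$.

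\begin{proposition}\label{normalized}
Let $M$ be a compact hyperk\"ahler manifold with free abelian fundamental group, and $a_1,\dots,a_{4m}$ a basis of $H^1(M,\Z)$. Then
\begin{description}
\item[(i)] $\int_Ma_1\cdots a_{4m}\,\hat A(M)\neq0$.
\item[(ii)] Every normalized hyperk\"ahler metric on $M$ satisfies $\|R\|^2_{L^2}\leq C\Vol(M)$, where $C$ depends only on the smooth manifold $M$.
\end{description}
\end{proposition}

\begin{proof}
Up to sign, the class $a_1\cdots a_{4m}$ is Poincar\'e dual to the fibre $X$, whose normal bundle is trivial. So the integral in (i) is $\pm\prod(n_i+1)$. In the same way,
\[
\prod_i\sqrt{\hat A}\,[X_i]=\Big|\int_Ma_1\cdots a_{4m}\sqrt{\hat A}(M)\Big|,
\]
and the right hand side does not depend on the hyperk\"ahler structure. There are at most $n$ factors on the left. Each is a positive rational number whose denominator is bounded in terms of $n$. Hence each factor is bounded above in terms of $M$. It remains to apply Theorem \ref{hitchin_sawon} to the summands of
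\[
\|R\|^2_{L^2(M)}=\Vol(M)\sum_i\|R\|^2_{L^2(X_i)}.\qedhere
\]
\end{proof}

\subsection{Closedness}

\begin{theorem}\label{closed}
Let $M$ be compact, and let $(I_k,J_k,K_k)$ be structures of hyperk\"ahler type converging uniformly to a hypercomplex structure $(I,J,K)$. Then $(I,J,K)$ is of hyperk\"ahler type.
\end{theorem}

\begin{proof}
A parallel metric on a finite Galois covering can be averaged over the deck group. We may therefore assume that $\pi_1(M)$ is free abelian, of rank $4m$. We pass to subsequences without further notice. The symbols $\nabla$, $R$ refer to the limit structure, and $\dagger$ applied to an object with index $k$ is taken with respect to $J_k$. Fix a quaternionic Hermitian metric $h$ for $(I,J,K)$. Its averages $h_k$ over $1,I_k,J_k,K_k$ converge uniformly to $h$.

\medskip

{\bf Step 1: choice of the metrics.} The parallel $(1,0)$-forms of the $k$-th structure form a space of dimension $2m$, on which $\dagger$ acts antiunitarily for the $L^2$-product of $h_k$. Choose an orthonormal basis of the form $\alpha_{k,j},\alpha_{k,j}^\dagger$, $j=1,\dots,m$. By Lemma \ref{compactness}, it converges to an orthonormal system of holomorphic forms $\alpha_j,\alpha_j^\dagger$. These are parallel by Claim \ref{parallel}.

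A non-zero parallel real 1-form has no zeros, so it is not exact. Hence the classes of $\alpha_j,\alpha_j^\dagger$ and of their conjugates form a basis of $H^1(M,\C)$. The classes of $\alpha_{k,j},\alpha_{k,j}^\dagger$ and of their conjugates converge to this basis.

Let $g_k$ be the normalized hyperk\"ahler metric of the $k$-th structure whose flat part corresponds to the positive form $\sum_j\alpha_{k,j}^\dagger\wedge\alpha_{k,j}$. The volume of the torus is, up to a constant, the absolute value of the determinant of the period matrix of these 1-forms. Therefore $\Vol(M,g_k)$ has a finite positive limit. (If $m=0$, it equals 1.) By Proposition \ref{normalized} (ii), the curvature $R_k$ of $g_k$ satisfies
\begin{equation}\label{bounded_energy}
\sup_k\|R_k\|_{L^2(g_k)}<\infty.
\end{equation}

Let $\Omega_k$ be the positive form of $g_k$, and put
\[
\Theta_k:=\Omega_k^n,\qquad\beta_k:=\Omega_k^{n-1},\qquad\sigma_k:=\beta_k/\Theta_k.
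\]
Both $\|\Theta_k\|^2_{L^2(h_k)}$ and $\Vol(M,g_k)$ are fixed multiples of $\int_M\Theta_k\wedge\bar\Theta_k$. By Lemma \ref{compactness}, $\Theta_k$ converges to a non-zero holomorphic form $\Theta$. This form is $J$-real, so it is parallel by Claim \ref{parallel}, and it vanishes nowhere.

\medskip

{\bf Step 2: the norms $N_k:=\|\beta_k\|_{L^2(h)}$ are bounded.} Suppose that $N_k\to\infty$. By Lemma \ref{compactness} and Claim \ref{parallel}, the forms $\beta_k/N_k$ converge in $L^2$ and almost everywhere to a parallel $J$-real form $\beta\neq0$. The bivector $\sigma:=\beta/\Theta$ is almost everywhere the limit of $\sigma_k/N_k$, so it is semipositive. Let $F\neq0$ be its support.

The closed forms $\Tr(R\wedge R)$ and $\Tr(R_k\wedge R_k)$ are cohomologous, since they come from two connections on the same bundle. By \eqref{energy},
\[
\int_M\Tr(R\wedge R)\wedge\frac{\beta_k}{N_k}\wedge\frac{\bar\beta_k}{N_k}
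=\frac{c_n}{N_k^2}\,\|R_k\|^2_{L^2(g_k)}.
\]
The right hand side tends to zero by \eqref{bounded_energy}. Convergence in $L^2$ allows us to pass to the limit on the left, and we obtain $\int_M\Tr(R\wedge R)\wedge\beta\wedge\bar\beta=0$. Claim \ref{positivity} gives $R_F=0$. By Theorem \ref{vanishing}, $F$ lies in the kernel of all Pontryagin forms of $\nabla$.

Our choice of the flat metric gives $\sigma_k(\alpha_{k,j}^\dagger\wedge\alpha_{k,j})=1/n$. Dividing by $N_k$ and passing to the limit, we find $\sigma(\alpha_j^\dagger\wedge\alpha_j)=0$. Since $\sigma$ is semipositive, $\alpha_j$ and $\alpha_j^\dagger$ vanish on $F$. Therefore $F$ lies in the kernel of the top degree component of
\[
\hat A(\nabla)\wedge\bigwedge_{j=1}^m\Big(\alpha_j\wedge\alpha_j^\dagger\wedge\bar{\alpha_j}\wedge\bar{\alpha_j^\dagger}\Big).
\]
A form of top degree with non-zero kernel is zero. However, the integral of this form is a non-zero multiple of the number in Proposition \ref{normalized} (i). This contradiction shows that the $N_k$ are bounded.

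\medskip

{\bf Step 3: the limit metric.} Lemma \ref{compactness} now applies to the forms $\beta_k$ themselves. Their limit $\beta_\infty$ is parallel by Claim \ref{parallel}, and $\sigma_k$ converges almost everywhere to the parallel semipositive bivector $\sigma_\infty:=\beta_\infty/\Theta$. The pairing of $\sigma_k^n$ with $\Theta_k$ is a non-zero constant depending only on $n$. The same constant is the pairing of $\sigma_\infty^n$ with $\Theta$. Thus $\sigma_\infty$ is non-degenerate. Its support is $TM$, and its inverse gives a parallel quaternionic Hermitian metric on $M$.
\end{proof}

Theorem \ref{open} and Theorem \ref{closed} together prove Theorem \ref{main}.

\begin{corollary}
Let $(I_t,J_t,K_t)$ be hypercomplex structures on a compact manifold, depending $C^0$-continuously on a point $t$ of a connected topological space. If one of them is of hyperk\"ahler type, then all of them are. \qed
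\end{corollary}

\section{Appendix. A non-compact limit which is not hyperk\"ahler}

The proof of Theorem \ref{closed} uses characteristic numbers twice. Here we show that some global argument is unavoidable: on an open manifold the theorem fails, even for smooth convergence.

Let $S$ be a hyperk\"ahler K3 surface, and $\Delta\subset S\times S$ the diagonal. It is totally geodesic, and its normal bundle $N$ is isomorphic to $TS$ as a bundle with connection. The normal exponential map identifies a neighbourhood of $\Delta$ with an open disc bundle $U\subset N$. For $0<t\leq1$ let $\delta_t:U\arrow U$ be the fibrewise multiplication by $t$. The pullbacks $\delta_t^*(I,J,K)$ are structures of hyperk\"ahler type on $U$.

\begin{proposition}
As $t\to0$, the structures $\delta_t^*(I,J,K)$ converge with all derivatives, uniformly on compact sets, to a hypercomplex structure on $U$ which is not of hyperk\"ahler type.
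\end{proposition}

\begin{proof}
Take local coordinates $(x,v)$ on $N$, linear in $v$. Each $L\in\{I,J,K\}$ preserves the tangent and the normal spaces of $\Delta$. In block form,
\[
L=\begin{pmatrix}A&B\\C&D\end{pmatrix},\qquad
\delta_t^*L=\begin{pmatrix}A(x,tv)&tB(x,tv)\\t^{-1}C(x,tv)&D(x,tv)\end{pmatrix},
\]
with $B(x,0)=C(x,0)=0$. So a smooth limit exists, and it is hypercomplex.

In the limit the upper right block vanishes, and the projection $U\arrow\Delta$ is holomorphic for $I$, $J$ and $K$. Let $F$ be its vertical tangent bundle. Then $F^{1,0}$ is holomorphic and preserved by $\dagger$, so it is parallel, as in Claim \ref{parallel}. On each fibre the limit structure has constant coefficients. Hence $R_F=0$.

Suppose that the limit has a parallel metric. Then $F$ is tangent to a flat factor of a local Riemannian product, and $R(y,z)F=0$ for all $y,z$. On the other hand, take $y,z$ tangent to $\Delta$. For each $t>0$, the curvature operator $R_t(y,z)$ acts on the normal space as the curvature of $S$, because $d\delta_t$ is scalar on this space and is the identity on $T\Delta$. The same is then true in the limit. Since $S$ is not flat, we have a contradiction.
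\end{proof}

{\small
\begin{thebibliography}{LS2}

\bibitem[AV]{AV} E. Amerik, M. Verbitsky, {\em Teichm\"uller space for hyperk\"ahler and symplectic structures}, arXiv:1503.01201.

\bibitem[Bea]{Bea} A. Beauville, {\em Vari\'et\'es K\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Diff. Geom. 18 (1983), 755--782.

\bibitem[Bes]{Bes} A. Besse, {\em Einstein manifolds}, Springer, 1987.

\bibitem[Bo]{Bo} C. P. Boyer, {\em A note on hyperhermitian four-manifolds}, Proc. Amer. Math. Soc. 102 (1988), 157--164.

\bibitem[Ca]{Ca} F. Catanese, {\em Deformation types of real and complex manifolds}, arXiv:math/0111245.

\bibitem[FG]{FG} A. Fino, G. Grantcharov, {\em Properties of manifolds with skew-symmetric torsion and special holonomy}, Adv. Math. 189 (2004), 439--450.

\bibitem[Hi]{Hi} H. Hironaka, {\em An example of a non-K\"ahlerian complex-analytic deformation of K\"ahlerian complex structures}, Ann. of Math. 75 (1962), 190--208.

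\bibitem[HS]{HS} N. Hitchin, J. Sawon, {\em Curvature and characteristic numbers of hyperk\"ahler manifolds}, Duke Math. J. 106 (2001), 599--615.

\bibitem[Ka]{Ka} M. Kapranov, {\em Rozansky--Witten invariants via Atiyah classes}, Compositio Math. 115 (1999), 71--113.

\bibitem[KS]{KS} K. Kodaira, D. C. Spencer, {\em On deformations of complex analytic structures, III}, Ann. of Math. 71 (1960), 43--76.

\bibitem[Li1]{Li1} M.-L. Li, {\em Smooth limits of compact K\"ahler manifolds with vanishing first Chern class, I}, arXiv:2611.11925.

\bibitem[Li2]{Li2} M.-L. Li, {\em Smooth limits of compact K\"ahler manifolds with vanishing first Chern class, II}, arXiv:2611.35598.

\bibitem[LS1]{LS1} K. Liu, Y. Shen, {\em Limits of hyperk\"ahler manifolds and moduli spaces of sheaves on K3 surfaces}, arXiv:2605.18065.

\bibitem[LS2]{LS2} K. Liu, Y. Shen, {\em Families of compact complex manifolds with a K\"ahler fibre}, arXiv:2612.03350.

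\bibitem[Ob]{Ob} M. Obata, {\em Affine connections on manifolds with almost complex, quaternion or Hermitian structure}, Japan. J. Math. 26 (1956), 43--77.

\bibitem[PP]{PP} H. Pedersen, Y. S. Poon, {\em Deformations of hypercomplex structures}, J. Reine Angew. Math. 499 (1998), 81--99.

\bibitem[Pe]{Pe} A. Perego, {\em K\"ahlerness of moduli spaces of stable sheaves over non-projective K3 surfaces}, arXiv:1703.02001.

\bibitem[PV]{PV} A. Pipitone Federico, M. Verbitsky, {\em Exotic hypercomplex structures on a torus do not exist}, arXiv:2506.18179.

\bibitem[Sa]{Sa} S. Salamon, {\em Differential geometry of quaternionic manifolds}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986), 31--55.

\bibitem[Si]{Si} C. Simpson, {\em Mixed twistor structures}, arXiv:alg-geom/9705006.

\bibitem[V1]{V1} M. Verbitsky, {\em Hypercomplex structures on K\"ahler manifolds}, arXiv:math/0406390.

\bibitem[V2]{V2} M. Verbitsky, {\em Hypercomplex manifolds with trivial canonical bundle and their holonomy}, arXiv:math/0406537.

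\end{thebibliography}
}

\end{document}
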